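\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pt}{\mathbb{P}_t}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title[Values and zeros of the Hurwitz zeta function]{Gaussian values, zeros and log-integrability of the Hurwitz zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hurwitz zeta function $\zeta(s,\alpha)$ near the critical line. For almost every $\alpha$, we prove that its values on the critical line are asymptotically complex Gaussian, as conjectured by Heap and Sahay, and we find the limiting horizontal distribution of its zeros. In particular, asymptotically half of the zeros lie strictly on each side of the critical line. The proofs follow the scheme of de-randomisation and log-integrability used by Sartori for toral eigenfunctions. The main new ingredient is a resampling of $\alpha$, one scale at a time, which produces a Gaussian limit from moments of order at most four.
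\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Hurwitz zeta function and the Gaussian model}
For $0<\alpha\le 1$, the Hurwitz zeta function is the meromorphic continuation of
$$\zeta(s,\alpha)=\sum_{m\ge0}(m+\alpha)^{-s},\qquad \re s>1 .$$
We are concerned with its values and its zeros near the line $\re s=1/2$. Write
$$M_k(T;\alpha)=\int_T^{2T}|\zeta(\tfrac12+it,\alpha)|^{2k}dt .$$
It is classical that $M_1(T;\alpha)\sim T\log T$ for every $\alpha$, see \cite{LG}. Finer statistics depend on the arithmetic of $\alpha$. For $\alpha=1$, Selberg's central limit theorem says that the \emph{logarithm} of $\zeta(\frac12+it)$ is asymptotically Gaussian. For rational $\alpha$, the function is a combination of Dirichlet $L$-functions, and $M_k$ is expected to have order $T(\log T)^{k^2}$, see Sahay \cite{Sah}.

Irrational parameters behave differently. Heap and Sahay \cite{HS} proved that
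\begin{equation}\label{HS}
M_2(T;\alpha)\lesssim T(\log T)^2
\end{equation}
for every irrational $\alpha$ with irrationality exponent less than $3$. They deduced that $M_k$ has order $T(\log T)^k$ for $0\le k\le2$, and they conjectured that, for typical irrational $\alpha$, the values of $\zeta(\frac12+it,\alpha)$ \emph{themselves} are Gaussian. The heuristic is that the terms $(m+\alpha)^{-it}$ should act as independent random variables. For a related model, in which $n^{it}$ is replaced by a random multiplicative function, Gaussian limits were obtained by Benatar, Nishry and Rodgers \cite{BNR} and by Soundararajan and Xu \cite{SX}. For the zeta function itself, the sums involved have length $T^{1/2}$, and their moments beyond the fourth are out of reach.

\vspace{2mm}

The number of zeros $\rho=\beta+i\gamma$ of $\zeta(s,\alpha)$ with $T<\gamma\le 2T$ is
\begin{equation}\label{total}
(1+o(1))\,\frac{T\log T}{2\pi},
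\end{equation}
see \cite[Chapter 8]{LG}. Davenport and Heilbronn \cite{DH} and Cassels \cite{Cas} showed that, unless $\alpha\in\{1/2,1\}$, there are zeros even in $\re s>1$. Gonek \cite{Gon} showed, for six rational values of $\alpha$, that the proportion of zeros on the critical line is less than one. For every $\alpha$, Littlewood's lemma and the mean square give
\begin{equation}\label{upper}
\sum_{T<\gamma\le2T,\ \beta>1/2}\left(\beta-\tfrac12\right)\le \frac{T}{4\pi}\log\log T+O(T),
\end{equation}
compare Garunk\v{s}tis and Steuding \cite{GS}. We know of no irrational $\alpha$ for which the limit law of the values on the critical line, or the proportion of zeros on it, has been determined. Here we determine both for almost every $\alpha$.

\vspace{2mm}

Our approach is modelled on Sartori's asymptotic law for the nodal length of toral eigenfunctions \cite{Sar}, whose proof has two steps. First, by Bourgain's de-randomisation \cite{Bou}, a deterministic function observed around a random point is close to a Gaussian one. Second, the absence of additive relations among the frequencies makes their difference set a $\Lambda(p)$-system. By work of Nazarov \cite{Naz}, the logarithm of the function is then integrable to high powers, so the points where the Gaussian approximation fails carry few zeros.

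In our setting the random point is the height $t$, and $1/\log T$ plays the role of the Planck scale. Both steps need a new argument, because high moments are available only for a short initial segment of the series. For the first step, we cut the series into blocks which oscillate in $\alpha$ at well-separated rates. A suitable small change of $\alpha$ leaves the earlier blocks almost unchanged, and turns the next block into an almost orthogonal copy of itself. A bounded function cannot correlate with many almost orthogonal functions. So, for most $\alpha$, the next block is decorrelated from all the earlier ones. For the second step, we isolate the short segment by a convolution and use the $\Lambda(p)$ property only there.

\subsection{Statement of the main results}
The first result proves the Gaussian conjecture of Heap and Sahay for almost every parameter.

\begin{thm}\label{thm:clt}
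For almost every $\alpha\in(0,1)$ the following holds. If $B\subset\mathbb{C}$ is a Borel set whose boundary has measure zero, then
$$\lim_{T\to\infty}\frac1T\meas\left\{t\in[T,2T]:\frac{\zeta(\frac12+it,\alpha)}{\sqrt{\log T}}\in B\right\}=\frac1\pi\iint_B e^{-x^2-y^2}dx\,dy .$$
Moreover, $M_k(T;\alpha)\sim\Gamma(k+1)\,T(\log T)^k$ for every real $0\le k<2$.
\end{thm}

The exceptional set comes from a Borel--Cantelli argument. Thus we do not obtain the Gaussian law for any named $\alpha$, and the case of algebraic $\alpha$ remains open. We also prove no asymptotic formula for $M_k$ with $k\ge2$.

\vspace{2mm}

To describe the zeros, let $N(\sigma;T)$ be the number of zeros of $\zeta(s,\alpha)$ with $\beta>\sigma$ and $T<\gamma\le2T$, counted with multiplicity. Put
$$p(a)=\frac1{2a}-\frac1{e^{2a}-1},\qquad p(0)=\frac12 .$$
This continuous function decreases from $1$ to $0$ on $\mathbb{R}$. It also governs the zeros of random polynomials near the unit circle, see Shepp and Vanderbei \cite{SV}.

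\begin{thm}\label{thm:zeros}
For almost every $\alpha\in(0,1)$ and every $a\in\mathbb{R}$, we have
\begin{equation}\label{law}
N\left(\frac12+\frac a{\log T};T\right)=(p(a)+o(1))\,\frac{T\log T}{2\pi}.
\end{equation}
In particular, $o(T\log T)$ of the zeros with $T<\gamma\le2T$ lie on the critical line, and asymptotically half lie on each side of it. Moreover, if $\gamma_0$ is Euler's constant, then
\begin{equation}\label{sum}
\sum_{T<\gamma\le2T,\ \beta>1/2}\left(\beta-\tfrac12\right)=\frac T{4\pi}\big(\log\log T+\log\alpha-\gamma_0+o(1)\big).
\end{equation}
\end{thm}

The passage from values to zeros rests on a log-integrability estimate, which holds under an explicit Diophantine condition.

\begin{defn}
A real number $\alpha$ is of \emph{finite type} if, for every $d\ge1$, there are $c,B>0$ such that $|P(\alpha)|\ge cH^{-B}$ for every non-zero $P\in\mathbb{Z}[x]$ of degree at most $d$ with coefficients bounded by $H$.
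\end{defn}

These are the $S$-numbers and $T$-numbers of Mahler's classification. By theorems of Mahler, almost every real number is of finite type, and so are $1/e$, $1/\pi$ and $\log2$, see \cite{Bug}.

\begin{prop}\label{prop:log}
Let $\alpha\in(0,1)$ be of finite type, let $a\in\mathbb{R}$, and let $q\ge1$ be an integer. There is $C=C(\alpha,a,q)$ such that, for all large $T$,
$$\frac1T\int_T^{2T}\left|\log\frac{|\zeta(\frac12+\frac a{\log T}+it,\alpha)|}{\sqrt{\log T}}\right|^qdt\le C .$$
\end{prop}

\begin{cor}\label{cor:explicit}
If $\alpha\in(0,1)$ is of finite type, then \eqref{upper} holds with equality.
\end{cor}

\subsection{Notation}
We write $L=\log T$ and $e(x)=e^{2\pi ix}$. We let $\|x\|$ be the distance from $x$ to $\mathbb{Z}$, and $d(\cdot)$ the divisor function. The symbols $\E_t$ and $\Pt$ denote expectation and probability for $t$ uniform in $[T,2T]$. We denote by $\cG$ a complex Gaussian variable with density $\pi^{-1}e^{-|z|^2}$, and we set
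$$Z_a(t)=L^{-1/2}\,\zeta\left(\tfrac12+\tfrac aL+it,\alpha\right),\qquad v(a)=\int_0^1e^{-2au}du=\frac{1-e^{-2a}}{2a}.$$
Both $A\lesssim B$ and $A=O(B)$ mean $|A|\le CB$. Unless we say otherwise, $C$ may depend on the fixed parameters, such as $a,q,J,\xi,\varepsilon$, but not on $T$. It may depend on $\alpha$ only when $\alpha$ is not being integrated over. We always take $T$ large in terms of the same parameters.

\section{Preliminaries}

\subsection{Approximations and mean values}
We use two standard approximations, see \cite[Chapters 3 and 4]{LG} and \cite{GLS}.

\begin{lem}\label{lem:afe}
Fix $0<\alpha<1$ and let $s=\sigma+it$ with $|\sigma-1/2|\le1/10$. If $T/2\le t\le3T$, then
\begin{equation}\label{simple}
\zeta(s,\alpha)=\sum_{0\le m\le T}(m+\alpha)^{-s}+O(T^{-1/3}).
\end{equation}
If $t\ge2\pi$, $y=\sqrt{t/2\pi}$ and $\omega(t)=(2\pi/t)^{it}e^{i(t+\pi/4)}$, then
\begin{equation}\label{afe}
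\zeta(s,\alpha)=\sum_{0\le m\le y}(m+\alpha)^{-s}+\Big(\frac{2\pi}t\Big)^{\sigma-\frac12}\omega(t)\sum_{1\le n\le y}e(-n\alpha)n^{s-1}+O(t^{-1/8}).
\end{equation}
\end{lem}

The mean value theorem of Montgomery and Vaughan \cite{MV} gives
\begin{equation}\label{mv}
\frac1T\int_{T_0}^{T_0+T}\Big|\sum_{0\le m\le T}c_m(m+x)^{\pm it}\Big|^2dt\lesssim\sum_m|c_m|^2 .
\end{equation}
The constant is absolute, for all $T_0\in\mathbb{R}$ and $0\le x\le1$, where $m=0$ is omitted if $x=0$. Combining this with \eqref{simple}, we get, uniformly for $|b|\le L/10$,
\begin{equation}\label{ms}
\frac1T\int_{T/2}^{3T}|Z_b(t)|^2dt\lesssim e^{2|b|}.
\end{equation}
In the same way, for $b,b'$ in a fixed bounded set,
\begin{equation}\label{cont}
\E_t|Z_b-Z_{b'}|^2\lesssim|b-b'|^2+T^{-1/2}.
\end{equation}

We also record some elementary bounds. For an interval $I\subset[T,2T]$, $\lambda\in\mathbb{R}$ and $P,Q>0$,
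\begin{equation}\label{osc}
\Big|\frac1T\int_Ie^{it\lambda}dt\Big|\le\min\Big(1,\frac2{T|\lambda|}\Big),\qquad \Big|\log\frac PQ\Big|\ge\frac{|P-Q|}{\max(P,Q)} .
\end{equation}
Treating separately the pairs with $1/2\le r/r'\le2$, we see that, for $X\ge2$,
\begin{equation}\label{pairs}
\sum_{1\le r,r'\le X}\frac{\max(r,r')}{\sqrt{rr'}\,(1+|r-r'|)}\lesssim X\log X .
\end{equation}

\subsection{Decomposition into blocks}\label{sec:blocks}
Fix $a\in\mathbb{R}$ and an even integer $J\ge4$. Put $\eta=J^{-2}$ and
$$U_j=\Big[\frac{j-1}J+\eta,\ \frac jJ-\eta\Big],\qquad \Delta_j=\frac1{\lceil T^{(j-1)/J}\rceil},\qquad 1\le j\le J .$$
The blocks with $j\le J/2$ come from the second sum in \eqref{afe}. For these we set $\omega_j=\omega(t)$ and
$$\cN_j=\Big\{n\in\mathbb{N}:\frac{\log n}L\in U_j\Big\},\qquad \psi_n(t,\alpha)=e(-n\alpha)n^{it},\qquad b_n=\frac{e^{-a}n^{a/L}}{\sqrt{nL}} .$$
The blocks with $j>J/2$ come from the first sum. For these we set $\omega_j=1$ and
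$$\cN_j=\Big\{n\in\mathbb{N}:1-\frac{\log n}L\in U_j\Big\},\qquad \psi_n(t,\alpha)=(n+\alpha)^{-it},\qquad b_n=\frac{n^{-a/L}}{\sqrt{nL}} .$$
The block to which $\psi_n$ and $b_n$ refer will be clear from the context. Define
$$D_j(t,\alpha)=\sum_{n\in\cN_j}b_n\psi_n(t,\alpha),\qquad V_j=\sum_{n\in\cN_j}b_n^2 .$$
In both cases $\cN_j\subset[T^\eta,T^{1/2-\eta}]$, $b_n\lesssim n^{-1/2}$, and
\begin{equation}\label{Vj}
V_j=\int_{U_j}e^{-2a(1-u)}du+o(1).
\end{equation}
The blocks are ordered so that $D_j$ oscillates in $\alpha$ with frequencies of size $T^u$, $u\in U_j$.

\begin{lem}\label{lem:blocks}
There is $C=C(a)$ such that, for every $\alpha\in(0,1)$,
$$\limsup_{T\to\infty}\ \E_t\Big|Z_a-\sum_{j=1}^J\omega_jD_j\Big|^2\le \frac CJ .$$
\end{lem}

\begin{proof}
Let $x\in\{0,\alpha\}$, let $|c_n|\lesssim(nL)^{-1/2}$, and let $y=y(t)\le\sqrt T$ be as in Lemma \ref{lem:afe}. Then
\begin{equation}\label{cutoff}
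\E_t\Big|\sum_{1\le n\le y(t)}c_n(n+x)^{\pm it}\Big|^2\le\sum_{n\le\sqrt T}|c_n|^2+o(1).
\end{equation}
Indeed, after expanding the square, each pair $n\ne n'$ is present for $t$ in a subinterval of $[T,2T]$. By \eqref{osc} and \eqref{pairs}, these pairs contribute $O(T^{-1/2}L)$.

Now divide \eqref{afe} by $\sqrt L$. Discard the term $m=0$, replace $(m+\alpha)^{-\sigma}$ by $m^{-\sigma}$, and replace $(2\pi/t)^{a/L}$ by $e^{-a}$. By \eqref{cutoff}, these changes cost $o(1)$ in mean square. What remains is $\sum_j\omega_jD_j$, together with the terms of the two sums which belong to no block. By \eqref{cutoff} again, the latter have mean square at most $C(a)J\eta+o(1)$.
\end{proof}

\subsection{Arithmetic background}
We need two statements about relations among the frequencies. The first concerns four frequencies from one block, on average over $\alpha$. Call $(n_1,n_2,n_3,n_4)$ \emph{trivial} if $\{n_1,n_2\}=\{n_3,n_4\}$ as multisets.

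\begin{lem}\label{lem:four}
Let $\mathcal{O}\subset\cN_j^4$ be any set of non-trivial quadruples. Let $|\theta_i|\le\Delta_j$ for $1\le i\le4$, and write $\alpha_i=\alpha+\theta_i$. Put
$$R(\alpha)=\sum_{\mathcal{O}}b_{n_1}b_{n_2}b_{n_3}b_{n_4}\,\E_t\Big[\psi_{n_1}(t,\alpha_1)\psi_{n_2}(t,\alpha_2)\overline{\psi_{n_3}(t,\alpha_3)\psi_{n_4}(t,\alpha_4)}\Big].$$
Then $\int_0^1|R(\alpha)|\,d\alpha\lesssim T^{-\eta/3}$, uniformly in $\mathcal{O}$ and the $\theta_i$.
\end{lem}

\begin{proof}
Write $r=n_1n_2$, $r'=n_3n_4$ and $h=n_1+n_2-n_3-n_4$. A pair is determined by its sum and its product, so $(r-r',h)\ne(0,0)$ on $\mathcal{O}$. Also $r,r'\le T^{1-2\eta}$, and each pair $(r,r')$ arises from $O(T^\varepsilon)$ quadruples. We take $\varepsilon=\eta/9$.

\emph{The case $j\le J/2$.} By \eqref{osc} and \eqref{pairs}, the terms with $r\ne r'$ contribute $O(T^{-2\eta+\varepsilon}L)$ for every $\alpha$. The terms with $r=r'$ form a trigonometric polynomial $\sum_{h\ne0}C_he(-h\alpha)$. Here $|C_h|\lesssim A_h$, where $A_h$ is the sum of $1/(n_1n_2)$ over the quadruples in $\cN_j^4$ with $r=r'$ and the given value of $h$. Such quadruples satisfy
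$$(n_1-n_3)(n_1-n_4)=n_1h .$$
So $n_1$ and $h\neq0$ determine the quadruple up to $O(T^\varepsilon)$ choices. Since $n_2\ge T^\eta$, we get $A_h\lesssim T^{2\varepsilon-\eta}$. On the other hand, $\sum_hA_h\le\sum_{r\le T}d(r)^2/r\lesssim T^\varepsilon$. Hence $\sum_h|C_h|^2\lesssim T^{3\varepsilon-\eta}=T^{-2\eta/3}$, and Parseval's identity finishes this case.

\emph{The case $j>J/2$.} Now $\Delta_j\le T^{-1/2}$. Put $P=(n_1+\alpha_1)(n_2+\alpha_2)$ and $Q=(n_3+\alpha_3)(n_4+\alpha_4)$. By \eqref{osc}, the quadruple contributes
$$\lesssim\frac{\max(r,r')}{\sqrt{rr'}}\min\Big(1,\frac1{T|P-Q|}\Big).$$
We have $P-Q=r-r'+h\alpha+E(\alpha)$, where $E$ is affine and both $E$ and $E'$ are $O(T^{-\eta})$ on $[0,1]$. If $|r-r'|>2|h|$, then $|P-Q|\ge|r-r'|/4$ on $[0,1]$. Otherwise $h\ne0$, and $P-Q$ is an affine function of $\alpha$ whose slope has modulus at least $|h|/2\ge(1+|r-r'|)/6$. Either way,
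$$\int_0^1\min\Big(1,\frac1{T|P-Q|}\Big)d\alpha\lesssim\frac L{T(1+|r-r'|)} .$$
Summing by means of \eqref{pairs} gives $\int_0^1|R|\,d\alpha\lesssim T^{-2\eta+\varepsilon}L^2$.
\end{proof}

The second statement concerns many frequencies from a short initial segment, for a fixed $\alpha$. It says that their differences form a $\Lambda(2k)$-system on $[T,2T]$, and it takes the place of the lemma on semi-correlations in \cite{Sar}. Write $\lambda_m=\log(m+\alpha)$.

\begin{lem}\label{lem:lambda}
Let $\alpha\in(0,1)$ be of finite type and let $k\ge1$ be an integer. There is $0<\delta\le1/4$ such that, for all complex numbers $q_{mm'}$ indexed by $0\le m\ne m'\le T^\delta$,
$$\E_t\Big|\sum_{m\ne m'}q_{mm'}e^{-it(\lambda_m-\lambda_{m'})}\Big|^{2k}\lesssim\Big(\sum_{m\ne m'}|q_{mm'}|^2\Big)^k .$$
\end{lem}

\begin{proof}
Put $M=T^\delta+1$ and expand the power. Each frequency has the form $\sum_{i\le2k}(\lambda_{m_i}-\lambda_{m_i'})$.

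The terms in which the multisets $\{m_i\}$ and $\{m_i'\}$ coincide add up to
$$\E\Big|\sum_{m\ne m'}q_{mm'}z_m\overline{z_{m'}}\Big|^{2k},$$
where the $z_m$ are independent and uniform on the unit circle. By Bonami's inequality \cite{Bon}, the $L^{2k}$ and $L^2$ norms of a quadratic polynomial in the $z_m,\overline{z_m}$ are comparable, with a constant depending only on $k$. So these terms obey the claimed bound.

For any other term, $\prod_i(x+m_i)-\prod_i(x+m_i')$ is a non-zero integer polynomial of degree at most $2k$, with coefficients bounded by $M^{2k}$. Let $B$ be the exponent in the definition of finite type for $d=2k$. By \eqref{osc}, the frequency has modulus $\gtrsim M^{-2k(B+1)}$. Hence these terms contribute
$$\lesssim\frac{M^{2k(B+1)}}T\Big(\sum|q_{mm'}|\Big)^{2k}\le\frac{M^{2k(B+2)}}T\Big(\sum|q_{mm'}|^2\Big)^k .$$
It suffices to take $\delta=1/(2k(B+2))$.
\end{proof}

\section{De-randomisation: Gaussian behaviour near the critical line}

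This section establishes the Gaussian law on every line at distance $O(1/L)$ from the critical line.

\begin{prop}\label{prop:clt}
For almost every $\alpha\in(0,1)$ and every $a\in\mathbb{R}$, the random variable $Z_a(t)$, with $t$ uniform in $[T,2T]$, converges in distribution to $\sqrt{v(a)}\,\cG$ as $T\to\infty$.
\end{prop}

We keep the notation of section \ref{sec:blocks}. To second order, the block $D_j$ enters the characteristic function only through the three functions in
$$\mathcal{Y}_j=\{D_j,\ D_j^2,\ |D_j|^2-V_j\}.$$

\subsection{Resampling the parameter}
Divide $[0,1]$ into intervals of length $\Delta_j$. Choose one of them uniformly, and then choose $\alpha,\alpha'$ independently and uniformly in it. Let $\E^*$ be the corresponding expectation. For $Y\in\mathcal{Y}_j$, put
$$K_Y(\alpha,\alpha')=\E_t\big[Y(t,\alpha)\overline{Y(t,\alpha')}\big].$$

\begin{lem}\label{lem:resample}
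For $1\le j\le J$ and $Y\in\mathcal{Y}_j$, we have
\begin{align}
\int_0^1\big|\E_t|D_j(t,\alpha)|^4-2V_j^2\big|\,d\alpha&\lesssim T^{-\eta/3},\label{fourth}\\
\E^*|K_Y(\alpha,\alpha')|&\lesssim T^{-\eta/3}.\label{decor}
\end{align}
\end{lem}

\begin{proof}
We drop the index $j$ and write $\theta=\alpha'-\alpha$. For $F\ge0$ supported in $[0,1]^2$,
\begin{equation}\label{density}
\E^*F(\alpha,\alpha')\le\frac1\Delta\int_{-\Delta}^\Delta\int_0^1F(\alpha,\alpha+\theta)\,d\alpha\,d\theta .
\end{equation}
Put
$$\kappa(t)=\sum_{n\in\cN}b_n^2\,\psi_n(t,\alpha)\overline{\psi_n(t,\alpha')},\qquad\text{so that } |\kappa|\le V\lesssim1 .$$
We expand each $K_Y$ and separate the diagonal terms. Using \eqref{osc} and \eqref{pairs} for the first line, and $\sum b_n^4\lesssim T^{-\eta}$ for the other two, we find
\begin{align*}
K_D&=\E_t\kappa+O(T^{-1/2}L),\\
K_{D^2}&=2\E_t\kappa^2+R_1+O(T^{-\eta}),\\
K_{|D|^2-V}&=\E_t|\kappa|^2+R_2+O(T^{-\eta}).
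\end{align*}
Here $R_1$ and $R_2$ are sums as in Lemma \ref{lem:four}. For $R_1$, the shifts are $(0,0,\theta,\theta)$ and all non-trivial quadruples occur. For $R_2$, the shifts are $(0,\theta,0,\theta)$ and we also require $n_1\ne n_3$ and $n_2\ne n_4$.

If $\theta=0$, then $\kappa=V$, so the second line and Lemma \ref{lem:four} give \eqref{fourth}. By \eqref{density}, Lemma \ref{lem:four} and the Cauchy--Schwarz inequality, \eqref{decor} will follow from
\begin{equation}\label{kappa}
\E^*\E_t|\kappa|^2\lesssim T^{-\eta}L^2 .
\end{equation}

Suppose that $j\le J/2$. Then $\kappa=\sum b_n^2e(n\theta)$, where $b_n^2$ is decreasing and $\min\cN\ge T^\eta/(2\Delta)$. Partial summation gives $|\kappa|\lesssim\Delta T^{-\eta}/\|\theta\|$.

Suppose that $j>J/2$. Then $\kappa=\sum b_n^2e^{it\mu_n}$ with $\mu_n=\int_\alpha^{\alpha'}(n+x)^{-1}dx$, and
$$|\mu_n-\mu_{n'}|\ge\frac{|\theta|\,|n-n'|}{4nn'} .$$
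Since $\max\cN\le2\Delta T^{1-\eta}$, the bound \eqref{osc} gives
$$\E_t|\kappa|^2\lesssim\sum_{n\in\cN}\frac1{n^2}+\sum_{n\ne n'\in\cN}\frac1{T|\theta|\,|n-n'|}\lesssim T^{-\eta}+\frac{\Delta T^{-\eta}L}{|\theta|} .$$

In both cases $\E_t|\kappa|^2\lesssim T^{-\eta}+\min(1,\Delta T^{-\eta}L/\|\theta\|)$. Integrating in $\theta$ by \eqref{density} proves \eqref{kappa}.
\end{proof}

Next we show that each block is decorrelated from the earlier ones. Given $\xi\in\mathbb{C}$, write
$$X_j=\re\big(\overline\xi\,\omega_jD_j\big),\qquad S_j=X_1+\dots+X_j,\qquad S_0=0 .$$

\begin{lem}\label{lem:indep}
Let $Y\in\mathcal{Y}_j$, and let $w(t)$ be a measurable function, not depending on $\alpha$, with $|w|\le1$. Then
$$\int_0^1\Big|\E_t\big[w(t)\,e^{iS_{j-1}(t,\alpha)}\,Y(t,\alpha)\big]\Big|\,d\alpha\lesssim T^{-\eta/6}.$$
\end{lem}

\begin{proof}
The derivative $\partial_\alpha\psi_n$ is either $-2\pi in\,\psi_n$ or $-it(n+\alpha)^{-1}\psi_n$. So \eqref{mv} gives
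$$\big(\E_t|\partial_\alpha D_l|^2\big)^{1/2}\lesssim T^{l/J-\eta}\qquad(1\le l\le J),$$
uniformly for $\alpha\in[0,1]$. Let $I$ be one of the intervals of length $\Delta_j$, let $\alpha_I$ be its left endpoint, and put $W_I(t)=w(t)e^{iS_{j-1}(t,\alpha_I)}$. For $l<j$ we have $\Delta_jT^{l/J-\eta}\le T^{-\eta}$. Therefore
$$\Big(\E_t\big|w(t)e^{iS_{j-1}(t,\alpha)}-W_I(t)\big|^2\Big)^{1/2}\lesssim T^{-\eta}\qquad(\alpha\in I).$$
By \eqref{fourth}, $\int_0^1\E_t|Y|^2d\alpha\lesssim1$. So we may replace $we^{iS_{j-1}}$ by $W_I$ on each $I$, at a total cost of $O(T^{-\eta})$.

Choose a measurable unimodular function $\epsilon$ on $I$ such that $\epsilon(\alpha)\E_t[W_I(t)Y(t,\alpha)]\ge0$. Since $|W_I|\le1$, the Cauchy--Schwarz inequality in $t$ gives
\begin{align*}
\frac1{|I|}\int_I\big|\E_t[W_IY]\big|\,d\alpha&=\E_t\Big[W_I(t)\,\frac1{|I|}\int_I\epsilon(\alpha)Y(t,\alpha)\,d\alpha\Big]\\
&\le\Big(\frac1{|I|^2}\int_I\int_I|K_Y(\alpha,\alpha')|\,d\alpha\,d\alpha'\Big)^{1/2}.
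\end{align*}
The average of the right-hand side over $I$ is at most $(\E^*|K_Y|)^{1/2}$. Now apply \eqref{decor}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:clt}}
We expand the characteristic function one block at a time. This is the classical device behind the central limit theorems for lacunary series and for martingales, compare \cite{SZ,McL}.

\begin{proof}
Let $T_\nu=\exp(\sqrt\nu)$. Then $T_{\nu+1}/T_\nu\to1$, and $\sum_\nu T_\nu^{-c}<\infty$ for every $c>0$. Hence the integrals in \eqref{fourth} and in Lemma \ref{lem:indep} are summable over $T=T_\nu$. So, for almost every $\alpha$, their integrands tend to zero along this sequence.

Fix an $\alpha$ for which this happens simultaneously for the following countably many choices: all $a\in\mathbb{Q}$, all $\xi\in\mathbb{Q}+i\mathbb{Q}$, all $J$ and $j$, all $Y\in\mathcal{Y}_j$, and all $w\in\{1,\omega_j,\omega_j^2\}$. Taking complex conjugates and replacing $\xi$ by $-\xi$, we also have $\E_t[e^{iS_{j-1}}\overline{wY}]\to0$.

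For now, let $T$ run through the $T_\nu$ and let $a,\xi$ be rational. In the next two displays which involve $O(\cdot)$ terms in $J$, and in the line after them, the implied constants depend only on $a$ and $\xi$, while $o(1)$ refers to $T\to\infty$ with $J$ fixed. We have
$$e^{iX_j}=1+iX_j-\tfrac12X_j^2+O(|X_j|^3),\qquad X_j^2=\tfrac12|\xi|^2|D_j|^2+\tfrac12\re\big(\overline\xi^2\omega_j^2D_j^2\big).$$
By the choice of $\alpha$ and by \eqref{Vj}, $\E_t|X_j|^3\le|\xi|^3(\E_t|D_j|^4)^{3/4}=O(J^{-3/2})+o(1)$. Multiply the expansion by $e^{iS_{j-1}}$ and average over $t$. The terms containing an element of $\mathcal{Y}_j$ or its conjugate tend to zero, so
$$\E_te^{iS_j}=\big(1-\tfrac14|\xi|^2V_j\big)\E_te^{iS_{j-1}}+O(J^{-3/2})+o(1).$$
By \eqref{Vj}, $V_j=O(1/J)$ and $\sum_jV_j=v(a)+O(1/J)+o(1)$. Take $J$ large enough that $|\xi|^2V_j\le1$ for all $j$. Iterating, and then using Lemma \ref{lem:blocks}, we obtain
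$$\E_te^{i\re(\overline\xi Z_a)}=e^{-|\xi|^2v(a)/4}+O(J^{-1/2})+o(1).$$
Let $T\to\infty$ and then $J\to\infty$. The limit is the characteristic function of $\sqrt{v(a)}\,\cG$. By \eqref{ms}, the characteristic functions of the $Z_a$ are equicontinuous, so the convergence extends to all $\xi\in\mathbb{C}$. This proves the proposition for rational $a$ along the sequence $T_\nu$.

Finally, let $a\in\mathbb{R}$, $a'\in\mathbb{Q}$ and $T_\nu\le T<T_{\nu+1}$. The uniform measures on $[T,2T]$ and $[T_\nu,2T_\nu]$ differ by $o(1)$ in total variation. The function $Z_{a'}$ formed with $T_\nu$ equals $(1+o(1))Z_{a''}$ formed with $T$, where $a''=a'L/\log T_\nu\to a'$. By \eqref{cont}, for every $\xi$,
$$\limsup_{T\to\infty}\Big|\E_te^{i\re(\overline\xi Z_a)}-e^{-|\xi|^2v(a')/4}\Big|\lesssim|a-a'|\qquad(|a-a'|\le1).$$
Letting $a'\to a$ completes the proof.
\end{proof}

\section{Log-integrability and small values}

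Throughout this section $\alpha\in(0,1)$ is of finite type and $a\in\mathbb{R}$ is fixed. We derive Proposition \ref{prop:log} from the fact that $Z_a$ is rarely small on a whole interval that is long compared with $1/L$.

\begin{prop}\label{prop:small}
Let $k\ge1$ be an integer. There is $c_0>0$ such that, uniformly for $1\le\ell\le\sqrt L$,
$$\Pt\Big(\max_{-\ell\le\tau\le\ell}|Z_a(t+\tau/L)|\le c_0\Big)\lesssim\ell^{-k}.$$
\end{prop}

Nazarov's theorem, in the form used in \cite{Sar}, does not apply here. The frequencies are not integers, and Lemma \ref{lem:lambda} covers only some of them. Instead we use analyticity, through the following standard estimate of Cartan type.

\begin{lem}\label{lem:cartan}
Let $f$ be holomorphic near the disc $|z|\le4$ and let $M\ge1$. Suppose that $\max_{|z|\le4}|f|\le e^M$ and $\max_{|z|\le1}|f|\ge e^{-M}$. Then
$$\int_{-1}^1\big|\log|f(x)|\big|^qdx\le C_qM^q .$$
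\end{lem}

\begin{proof}
Choose $|z_0|\le1$ with $|f(z_0)|\ge e^{-M}$. On the disc $|z-z_0|<3$, the Poisson--Jensen formula gives
$$u:=M-\log|f|=H+\sum_\rho G(\cdot,\rho).$$
Here $H\ge0$ is harmonic, $G\ge0$ is the Green function of the disc, and $\rho$ runs over the zeros of $f$ in the disc. The segment $[-1,1]$ lies in $|z-z_0|\le2$, where Harnack's inequality gives $H\le5H(z_0)$.

If $|\rho-z_0|\ge5/2$, then Harnack's inequality also gives $G(\cdot,\rho)\le9G(z_0,\rho)$ on the segment. If $|\rho-z_0|<5/2$, then $G(z_0,\rho)\ge\log(6/5)$ and $G(x,\rho)\le\log(6/|x-\rho|)$. In both cases $\|G(\cdot,\rho)\|_{L^q[-1,1]}\le C_qG(z_0,\rho)$. By Minkowski's inequality, $\|u\|_{L^q[-1,1]}\le C_qu(z_0)\le2C_qM$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:log} assuming Proposition \ref{prop:small}]
We regard $Z_a$ as a holomorphic function of a complex variable $t$. Put
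$$I(t)=\int_{-1}^1\big|\log|Z_a(t+\tau/L)|\big|^qd\tau .$$
By Fubini's theorem, $\E_t|\log|Z_a||^q\le\E_tI$.

We begin with a bound valid for every $t\in[T,2T]$. Choose $R=R(\alpha)\ge1$ such that $|\alpha^s\zeta(s,\alpha)-1|\le1/2$ for $\re s\ge R$, and let $f(z)=Z_a(t+Rz)$. Then $|f(-i)|\ge L^{-1/2}/2$. Also $|f|\le T^{O(1)}$ on $|z|\le4$, because $\zeta(s,\alpha)$ grows polynomially in vertical strips. Lemma \ref{lem:cartan}, with $M\lesssim L$, gives
\begin{equation}\label{crude}
I(t)\lesssim L^{q+1}.
\end{equation}

Now let $1\le\ell\le\sqrt L$ and $f(z)=Z_a(t+\ell z/L)$. By the sub-mean value inequality and \eqref{ms},
$$\E_t\max_{|z|\le4}|f(z)|^2\le\frac1\pi\iint_{|x+iy|\le5}\E_t|f(x+iy)|^2dx\,dy\lesssim e^{10\ell}.$$
Thus $\max_{|z|\le4}|f|\le e^{6\ell}$ outside a set of probability $O(e^{-2\ell})$. By Proposition \ref{prop:small} with $k=2q+2$, we have $\max_{|z|\le1}|f|\ge c_0$ outside a set of probability $O(\ell^{-2q-2})$. When both bounds hold, Lemma \ref{lem:cartan} applies with $M\lesssim\ell$ and gives $I(t)\le C\ell^{q+1}$, where $C$ does not depend on $\ell$. Hence
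$$\Pt\big(I>C\ell^{q+1}\big)\lesssim\ell^{-2q-2}\qquad(1\le\ell\le\sqrt L).$$
We sum over $\ell=2^n\le\sqrt L$, and use \eqref{crude} on the set where $I$ exceeds the last threshold. This gives
$$\E_tI\lesssim1+\sum_{n\ge0}2^{n(q+1)}2^{-n(2q+2)}+L^{q+1}L^{-q-1}\lesssim1 .\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{prop:small}}
\begin{proof}
Let $\delta$ be given by Lemma \ref{lem:lambda}. Choose a non-zero Schwartz function $g$ whose Fourier transform $\widehat g(u)=\int g(\tau)e^{-iu\tau}d\tau$ is supported in $(\delta/2,\delta)$. For real $t$, put
$$F(t)=L^{-1/2}\sum_{0\le m\le T}(m+\alpha)^{-1/2-a/L-it},\qquad A(t)=\int_{\mathbb{R}}F(t+\tau/L)g(\tau)\,d\tau .$$
By \eqref{simple}, $F=Z_a+o(1)$ uniformly on $[T/2,3T]$. The convolution keeps only a short segment of the series:
$$A(t)=\sum_{1\le m\le T^\delta}c_me^{-it\lambda_m},\qquad c_m=L^{-1/2}(m+\alpha)^{-1/2-a/L}\,\widehat g(\lambda_m/L).$$
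We have $|c_m|^2\lesssim(mL)^{-1}$, and
$$\sum_m|c_m|^2\longrightarrow V:=\int|\widehat g(u)|^2e^{-2au}du>0 .$$

We first show that the local mean square of $A$ is concentrated. Write
$$Q(t):=\frac1\ell\int_{-\ell/2}^{\ell/2}|A(t+\tau/L)|^2d\tau=\sum_m|c_m|^2+\sum_{m\ne m'}q_{mm'}e^{-it(\lambda_m-\lambda_{m'})},$$
where
$$|q_{mm'}|\le|c_mc_{m'}|\min\Big(1,\frac{2L}{\ell\,|\lambda_m-\lambda_{m'}|}\Big).$$
Since $L/\ell\ge1$, the sum of $|c_{m'}|^2$ over those $m'$ with $\lambda_{m'}$ in a given interval of length $L/\ell$ is $O(1/\ell)$. Therefore $\sum|q_{mm'}|^2\lesssim1/\ell$. Lemma \ref{lem:lambda} and Markov's inequality give
\begin{equation}\label{Q}
\Pt(Q<V/2)\lesssim\ell^{-k}.
\end{equation}

Next we control the tail of the convolution. Put
$$B(t)=\int_{|\tau|>\ell/2}|F(t+\tau/L)|\,|g(\tau)|\,d\tau,\qquad Q_1(t)=\frac1\ell\int_{-\ell/2}^{\ell/2}B(t+\tau/L)^2d\tau .$$
By \eqref{mv}, the mean square of $F$ is $O(1)$ on every interval of length $T$. Minkowski's inequality and the decay of $g$ then give $\E_tQ_1\lesssim\ell^{-k}$. So
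\begin{equation}\label{Q1}
\Pt(Q_1\ge V/5)\lesssim\ell^{-k}.
\end{equation}

Take $c_0=\sqrt V/(8\|g\|_{L^1})$, and suppose that $|Z_a(t+\tau/L)|\le c_0$ for all $|\tau|\le\ell$. Then $|F(t+\tau/L)|\le2c_0$ in the same range. Hence
$$|A(t+\tau/L)|\le\tfrac14\sqrt V+B(t+\tau/L)\qquad(|\tau|\le\ell/2),$$
and so $\sqrt{Q(t)}\le\frac14\sqrt V+\sqrt{Q_1(t)}$. Since $\frac14+\frac1{\sqrt5}<\frac1{\sqrt2}$, one of the events in \eqref{Q} and \eqref{Q1} must occur. This proves the proposition.
\end{proof}

\section{Concluding the proofs of the main results}

\subsection{Zeros and logarithmic means}
We write $x_+=\max(x,0)$.

\begin{lem}\label{lem:littlewood}
For fixed $\alpha\in(0,1)$ and $a\in\mathbb{R}$, we have
$$\frac{2\pi}T\sum_{T<\gamma\le2T}\Big(\beta-\frac12-\frac aL\Big)_+=\frac12\log L+\frac12\log\alpha+\E_t\log|Z_a|+o(1).$$
\end{lem}

\begin{proof}
The function $f(s)=\alpha^s\zeta(s,\alpha)$ has the same zeros as $\zeta(s,\alpha)$. It tends to $1$ exponentially fast as $\re s\to\infty$, and it grows polynomially in vertical strips. Put $\sigma=1/2+a/L$ and apply Littlewood's lemma \cite[\S9.9]{Tit} to the half-strip $\re s\ge\sigma$, $T\le\operatorname{Im}s\le2T$. The integrals of $\arg f$ along the horizontal sides are $O(L)$, by \cite[\S9.4]{Tit}. Hence
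$$2\pi\sum_{T<\gamma\le2T}(\beta-\sigma)_+=\int_T^{2T}\log|f(\sigma+it)|\,dt+O(L).$$
It remains to note that $|f(\sigma+it)|=\alpha^\sigma L^{1/2}|Z_a(t)|$.
\end{proof}

\subsection{Proof of theorems \ref{thm:clt} and \ref{thm:zeros}}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
The first assertion is Proposition \ref{prop:clt} with $a=0$. Almost every $\alpha$ has irrationality exponent $2$, so \eqref{HS} gives $\E_t|Z_0|^4\lesssim1$. For $0\le k<2$, the variables $|Z_0|^{2k}$ are therefore uniformly integrable. Hence $\E_t|Z_0|^{2k}\to\E|\cG|^{2k}=\Gamma(k+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeros}]
Let $\alpha$ be of finite type and satisfy the conclusion of Proposition \ref{prop:clt}. Almost every $\alpha$ has both properties. Since $\cG\ne0$ almost surely, $\log|Z_a|$ converges in distribution to $\log|\sqrt{v(a)}\,\cG|$. Proposition \ref{prop:log} with $q=2$ shows that these variables are uniformly integrable. As $|\cG|^2$ is exponentially distributed with mean one, it follows that
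\begin{equation}\label{logmean}
\E_t\log|Z_a|\longrightarrow\tfrac12\log v(a)-\tfrac12\gamma_0\qquad(a\in\mathbb{R}).
\end{equation}
For $a=0$, this and Lemma \ref{lem:littlewood} give \eqref{sum}.

Put $n_T(x)=2\pi(TL)^{-1}N(\frac12+\frac xL;T)$. For $a<b$, we subtract the identities of Lemma \ref{lem:littlewood} at $a$ and at $b$, and use \eqref{logmean}. Since $p=-\frac12(\log v)'$, we obtain
$$\int_a^bn_T(x)\,dx=\E_t\log|Z_a|-\E_t\log|Z_b|+o(1)\longrightarrow\int_a^bp(x)\,dx .$$
The function $n_T$ is non-increasing. So, for every $\varepsilon>0$,
$$\frac1\varepsilon\int_a^{a+\varepsilon}p(x)\,dx\le\liminf_{T\to\infty}n_T(a)\le\limsup_{T\to\infty}n_T(a)\le\frac1\varepsilon\int_{a-\varepsilon}^ap(x)\,dx .$$
Letting $\varepsilon\to0$ proves \eqref{law}, because $p$ is continuous.

The number of zeros on the critical line with $T<\gamma\le2T$ is at most
$$N\left(\tfrac12-\tfrac\varepsilon L;T\right)-N\left(\tfrac12;T\right)=\big(p(-\varepsilon)-p(0)+o(1)\big)\frac{TL}{2\pi}$$
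for every $\varepsilon>0$, and so it is $o(TL)$. Since $p(0)=1/2$, the assertion about the two sides of the line follows from \eqref{total}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:explicit}]
Proposition \ref{prop:log} with $q=1$ gives $\E_t\log|Z_0|=O(1)$. Now apply Lemma \ref{lem:littlewood} with $a=0$.
\end{proof}

\end{document}
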